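\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\bL}{\mathbf L}
\newcommand{\bF}{\mathbf F}
\newcommand{\CD}{\mathcal D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CP}{\mathcal P}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
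\newcommand{\del}{\partial}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\sing}{ss}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\mhom}{\mu\mathrm{hom}}

\begin{document}

\title{Simplicial volume of exact Lagrangian 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the simplicial volume of a closed orientable exact Lagrangian submanifold $L$ of a Weinstein 6-manifold $X$ with $c_1(X)=0$ by $C(1+n)^3$. Here $n$ is the number of points in which $L$ meets the cocores of $X$, and $C$ depends only on $X$. It follows that the area of $L$ bounds its simplicial volume. It also follows that simplicial volume is bounded on the orientable exact fillings of a fixed Legendrian surface in $S^5$, or in the cosphere bundle of a knot complement. Nothing is assumed about the prime or torus decomposition of $L$, or about its Maslov class.

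For the proof we show that the simplicial volume of every closed oriented 3-manifold is realized by a representation of rank four over one fixed valued skew field. We then compute the volume of this representation, through algebraic $K$-theory, from the sections of a sheaf over finitely many boxes that do not depend on $L$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conormal construction turns a knot into a Lagrangian submanifold of a cotangent bundle with Legendrian boundary. Holomorphic curves on this boundary give knot contact homology \cite{Ng,EENS}, and Shende \cite{Sh} and Ekholm--Ng--Shende \cite{ENS} showed that the boundary remembers the knot. Bae, Kim and Oh \cite{BKO1} took the cotangent bundle of the complement $M\setminus K$ as the ambient space and built a wrapped Fukaya category there, in order to bring the hyperbolic geometry of the complement into Floer theory. In \cite{BKO2} they used it to tell hyperbolic knots from torus knots.

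This article asks how much hyperbolic geometry a Lagrangian 3-manifold can carry inside a given symplectic manifold. The natural measure is Gromov's simplicial volume $\|L\|$. If $v_3$ is the volume of the regular ideal tetrahedron, then $v_3\|L\|$ is the total volume of the hyperbolic pieces in the geometric decomposition of a closed orientable 3-manifold $L$ \cite{Gr,So,Th}.

Floer theory bounds the homology of an exact Lagrangian in terms of intersection points or Reeb chords, also with local coefficients \cite{DRG}. Bounds of this kind cannot control $\|L\|$, since manifolds of Heegaard genus two have arbitrarily large volume. Sharper restrictions are known in special ambient spaces. A closed exact Lagrangian in a cotangent bundle is homotopy equivalent to the base \cite{Ab,Kr}, a dilation excludes aspherical Lagrangians \cite{SS}, and the fillings of the standard Legendrian sphere are strongly constrained \cite{KK,Sha}. On the other hand, one Legendrian can have many topologically distinct fillings \cite{CGHS}, and infinitely many up to Hamiltonian isotopy \cite{CG}. We know of no earlier bound for the simplicial volume of Lagrangians in a general Weinstein manifold.

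\subsection{Bounds for the simplicial volume}

Let $X$ be a Weinstein domain of dimension six with completion $\widehat X$, and let $D_1,\dots,D_m\subset\widehat X$ be the cocores of its 3-handles. For a Lagrangian $L$ transverse to them we put
\[
n(L)=\sum_{j=1}^m\#(L\cap D_j).
\]
All Lagrangians $L$ below are embedded and connected. Our main theorem is the following.

\begin{thm}\label{thm:main}
Suppose $c_1(X)=0$. There is a constant $C$, depending only on $X$, such that every closed orientable exact Lagrangian $L\subset\widehat X$ transverse to the cocores satisfies
\[
\|L\|\le C\,(1+n(L))^3 .
\]
\end{thm}

Averaging over perturbations of $L$ gives a metric form of this inequality. We write $\Area(L)$ for the 3-dimensional Riemannian measure of $L$.

\begin{thm}\label{thm:area}
Suppose $c_1(X)=0$, and fix a Riemannian metric on $X$. There is a constant $C$ such that every closed orientable exact Lagrangian $L\subset X$ satisfies
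\[
\|L\|\le C\,(1+\Area(L))^3 .
\]
\end{thm}

No bound on the curvature of $L$ is assumed. For example, if $X$ carries a Calabi--Yau structure, then its closed exact special Lagrangians in a fixed homology class have bounded simplicial volume, since they all have the same area.

Next we allow boundary. A \emph{filling} of a closed Legendrian surface $\Lambda\subset\del X$ is an exact Lagrangian in $\widehat X$ that agrees with the cone over $\Lambda$ outside a compact set. We regard it as a compact manifold with boundary $\Lambda$ and measure it by its double $DL$. If $L$ is hyperbolic of finite volume, with cusps or geodesic boundary, then $v_3\|DL\|=2\vol(L)$.

\begin{thm}\label{thm:filling}
Suppose $c_1(X)=0$, and let $\Lambda\subset\del X$ be a closed Legendrian surface disjoint from the cocores. There is a constant $C=C(X,\Lambda)$ such that every orientable filling $L$ of $\Lambda$ transverse to the cocores satisfies
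\[
\|DL\|\le C\,(1+n(L))^3 .
\]
In particular, for every closed Legendrian surface in the standard contact $S^5$, the numbers $\|DL\|$ are bounded over all its orientable fillings in $\C^3$.
\end{thm}

The objects of the category in \cite{BKO1} are exact Lagrangians in $T^*(M\setminus K)$ that are conical at infinity and have compact projection to $M\setminus K$. For them the theorem reads as follows.

\begin{cor}\label{cor:knot}
Let $K$ be a knot in a closed oriented 3-manifold $M$, and let $\Lambda$ be a closed Legendrian surface in the cosphere bundle of $M\setminus K$. The numbers $\|DL\|$ are bounded over all orientable fillings $L\subset T^*(M\setminus K)$ of $\Lambda$ with compact projection.
\end{cor}

The knot exterior is itself such a filling, of one component of the unit conormal of its boundary torus. It is the smoothing \cite{KO} of the microsupport considered in \cite[\S1.4]{BKO1}.

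\subsection{Construction of a volume representation}

Sheaves and Floer complexes see a Lagrangian through its local systems. A closed hyperbolic manifold has one of rank two that detects its volume. This is no longer so when the torus decomposition is nontrivial, because the holonomies of adjacent pieces do not agree on the torus between them. Over $\C$ one recovers volume in general only on finite covers, whose degrees are not controlled \cite{DLW,DLSW}. Such covers are useless for us, since our estimate depends on the rank.

We remove this obstacle by allowing the coefficients not to commute. In Section \ref{sec:skew} we construct one skew field $\CD\supset\C$ and define a volume $\Vol(W,V)\in\R$ for local systems $V$ of $\CD$-vector spaces on closed oriented 3-manifolds $W$. It is given by a bounded cocycle on $GL_N(\CD)$.

\begin{thm}\label{thm:realize}
Every closed connected oriented 3-manifold $W$ carries a local system $V$ of rank four over $\CD$ with $\Vol(W,V)=2v_3\|W\|$.
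\end{thm}

The cocycle is that of Goncharov \cite{Go}, in the form given by Bucher, Burger and Iozzi \cite{BBI}. What we add is its extension to a valued skew field, and the construction of $V$.

\subsection{Uniform estimates}

The second ingredient computes $\Vol(L,V)$ from a limited amount of data. As in Shende's embedding method \cite{Sh2,NS}, we lift $L$ to a Legendrian in $J^1\R^3$ without short Reeb chords. Guillermou's doubling \cite{Gu} turns $V$ into a sheaf on $\R^4$. The class of $(L,V)$ in $K_3(\CD)$ then appears as the value of a connecting homomorphism, in the spirit of Beilinson's $K$-theoretic characteristic cycles \cite{Be}. A related comparison of Chern--Simons invariants, for spectral networks, is due to Freed and Neitzke \cite{FN}.

The essential point is that this value can be computed on \emph{one finite grid, which is the same for all $L$}, although $L$ may be arbitrarily complicated below the scale of the grid. The sheaf has $O(1+n(L))$ independent sections over each box of the grid. All Lagrangians together therefore define a single $K_3$-class over a product of matrix rings, and one cycle representing this class bounds all the volumes. The idea of bounding many volumes by one fixed cycle goes back to the theory of mapping degree \cite{Gr,Re}. The uniform statements that we need are formulated in Part 1 and proved in Part 2.

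\subsection{Further perspective}

Exactness cannot be dropped from Theorem \ref{thm:area}. For every closed orientable $W$, the manifold $W\#(S^1\times S^2)$ has a Lagrangian embedding in $\C^3$ \cite{EEMS}, which can be scaled to have arbitrarily small area.

We do not know the best exponent, but it is at least one. Let $X$ be the disc cotangent bundle of a closed surface, twisted over a once-punctured torus with pseudo-Anosov monodromy $\phi$ along the curve $a$ and trivial monodromy along the curve $b$. The zero section over an exact simple closed curve in the class $a^nb$ is the mapping torus of $\phi^n$. Its simplicial volume is proportional to $n$, and its area is $O(n)$.

Simplicial volume does not see Seifert pieces, and we make no claim about them. Nor do we treat non-orientable Lagrangians or domains with $c_1\ne0$.

\subsection{Conventions}

\begin{itemize}
\item {\bf Jet space.} $J^1\R^3$ has coordinates $(q,p,t)$ and contact form $dt-p\,dq$. We identify $(q,p,t)$ with the ray of the covector $dt-p\,dq$ at $(q,t)$, so that $J^1\R^3\subset S^*\R^4$. Translation in $t$ is denoted by $T_s$.
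\item {\bf Coefficients.} Vector spaces over a skew field are right modules. We put $\kk=\Z[u^{\pm1}]$ with $\deg u=2$, so modules over $R[u^{\pm1}]$ are 2-periodic complexes. The dimension of such a complex over $\CD$ means $\dim H^0+\dim H^1$.
\item {\bf Categories.} Categories of sheaves are stable $\infty$-categories, and functors are derived. The results of \cite{KS} that we use hold for these coefficients \cite{RS,JT}. We write $K$ for connective $K$-theory, and a subscript $\Q$ for rationalization.
\end{itemize}

\section{Geometric preliminaries}

\subsection{Legendrian lifts}

Let $\lambda$ be the Liouville form of $X$, $\varphi^s$ its Liouville flow and $\fc$ its skeleton. The skeleton is the union of the stable manifolds of the zeros, which we call cells. We make the usual generic assumption that the zeros are hyperbolic and that no flow line runs from a zero of index three to another zero. The cocores are then disjoint proper Lagrangian planes, and the 3-cells are open in $\fc$.

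\begin{lem}\label{lem:embed}
Suppose $c_1(X)=0$. There are a compact neighborhood $X_0$ of $\fc$, a number $\delta>0$, an immersion $\iota:X_0\to T^*\R^3$ and a function $h$ with $\iota^*(p\,dq)=\lambda+dh$ such that
\begin{equation}\label{eq:j}
j(x,z)=(\iota(x),z+h(x))
\end{equation}
embeds $X_0\times[-2\delta,2\delta]$ into $J^1\R^3$.
\end{lem}

\begin{proof}
Since $X$ is homotopy equivalent to a 3-complex and $c_1(X)=0$, the complex bundle $TX$ is trivial. Fix a trivialization. We construct a strict contact immersion of a neighborhood of $\fc\times\{0\}$ in $(X\times\R,dz-\lambda)$ into $J^1\R^3$. It will be injective on $\fc\times\{0\}$, and its differential on the contact planes will be homotopic to the trivialization.

We add the cells in order of increasing critical value. The next cell is an isotropic open disc in $X\times\{0\}$, and the map is already defined outside a compact part of it. By the relative $h$-principle for isotropic immersions \cite[Chapter 7]{CE}, the map extends to an isotropic immersion of the disc in the formal class given by the trivialization. Since $3+3<7$, a generic extension is injective and misses the images of the earlier cells. The isotropic neighborhood theorem \cite[Chapter 6]{CE} thickens it to a strict contact immersion.

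A strict contact map commutes with the Reeb flows, so it has the form \eqref{eq:j}. Finally, an immersion that is injective on a compact set is injective near that set.
\end{proof}

\begin{defn}\label{def:adm}
Fix $\delta>0$ and a compact set $\Omega\subset J^1\R^3$ with $\Omega\cap T_\delta\Omega=\emptyset$. A closed connected oriented Legendrian $\bL\subset\Omega$ is \emph{admissible} if
\begin{enumerate}
\item $\bL\cap T_s\bL=\emptyset$ for $0<s\le\delta$;
\item $\bL$ is real analytic, and its front projection to $\R^4$ has finite fibers.
\end{enumerate}
We write $\bL^{(2)}=\bL\cup T_\delta\bL$.
\end{defn}

Condition (1) is open. Condition (2) can be achieved by a $C^\infty$-small perturbation: Legendrians with stable, hence finite, front singularities are open and dense in this dimension \cite[\S21]{AGV}, and analytic Legendrians are dense \cite[Chapter 6]{CE}.

A point of a front is \emph{regular} if it has a single preimage and the front projection is an immersion there. The non-regular points of the front of $\bL^{(2)}$ form a subanalytic set of dimension at most two.

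\subsection{Microlocal sheaves}

Let $Y$ be a manifold and $\pi:S^*Y\to Y$ the projection. We write $\sing(F)\subset S^*Y$ for the microsupport of a sheaf $F$ at infinity. The Kashiwara--Schapira stack $\msh$ is a sheaf of categories on $S^*Y$ whose morphism sheaves are $\mhom$. Its part $\msh_\Lambda$ supported on a Legendrian $\Lambda$ is locally constant along $\Lambda$, and its fiber is the category of modules over the coefficient ring.

By Lemma \ref{lem:trivial}, $\msh_{\bL}$ is constant over $\kk$ when $\bL$ is admissible. We fix a trivialization for each $\bL$ and translate it to $T_\delta\bL$. A sheaf $F$ of $A$-modules with $\sing(F)\subset\bL^{(2)}$, where $A$ is a $\kk$-algebra, then has a \emph{microlocalization} $m(F)$. This is a local system of $A$-modules on $\bL^{(2)}$. Over a regular point of the front its stalk is, up to shift, the cone of the natural map between the stalks of $F$ on the two sides.

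\begin{prop}\label{prop:double}
Let $\bL$ be admissible, let $R$ be $\Z$ or a skew field, and let $V$ be a local system of free $R$-modules of rank $r$ on $\bL$. There is a compactly supported sheaf $F$ of $R[u^{\pm1}]$-modules on $\R^4$ with
\[
\sing(F)\subset\bL^{(2)},\qquad m(F)|_{\bL}\cong V\otimes\kk,
\]
such that the stalks of $m(F)$ on $T_\delta\bL$ are also free of rank $r$, up to shift.
\end{prop}

\begin{proof}
The doubling theorem says the following. For every section of $\msh_\bL$ and all small $s>0$ there is a sheaf, supported near the front, with microsupport in $\bL\cup T_s\bL$. Its microlocalization along $\bL$ is the given section, and along $T_s\bL$ it is a shift of the translated section. This is due to Guillermou \cite[Part 11]{Gu}. See \cite[\S6]{NS} and \cite[\S4]{KL} for general coefficients.

By Definition \ref{def:adm}(1), the isotopy from $T_s\bL$ to $T_\delta\bL$ extends to a compactly supported contact isotopy that fixes a neighborhood of $\bL$. Its quantization \cite{GKS} carries the doubled sheaf to $F$.
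\end{proof}

\section{A choice of skew field}\label{sec:skew}

\subsection{Hahn series and their automorphisms}

Let $\F=\C((\e^\R))$ be the field of Hahn series, with valuation $v$. It is algebraically closed and maximal. By an \emph{automorphism} of $\F$ we mean a $\C$-linear field automorphism that preserves the valuation ring.

\begin{lem}\label{lem:aut}
Let $x,y\in\F^\times$ satisfy $v(y)=\sqrt2\,v(x)>0$. There is an automorphism of $\F$ with $\e\mapsto x$ and $\e^{\sqrt2}\mapsto y$.
\end{lem}

\begin{proof}
Extend $1,\sqrt2$ to a $\Q$-basis of $\R$. Since $\F^\times$ is divisible, there is a homomorphism $\mu:\R\to\F^\times$ with $\mu(1)=x$, $\mu(\sqrt2)=y$ and $v(\mu(r))=r\,v(x)$. Then $\e^r\mapsto\mu(r)$ defines an isomorphism of valued fields $\C(\e^\R)\to\C(\mu(\R))$. The field $\F$ is a maximal immediate extension of both. In residue characteristic zero such extensions are unique \cite{Ka}, so the isomorphism extends to $\F$.
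\end{proof}

Let $G$ be the free group on the set of all automorphisms of $\F$. It acts on $\F$. Fix a bi-invariant order on $G$, and let
\[
\CD=\F((G))
\]
be the Malcev--Neumann skew field \cite[\S2.4]{Co}. Its elements are the series $\sum a_gg$ with well-ordered support, and $ga=g(a)g$. Thus \emph{every automorphism of $\F$ is induced by a conjugation in $\CD$}.

Let $\CO\subset\CD$ consist of $0$ and the series whose leading term $ag$ has $g>1$, or has $g=1$ and $v(a)\ge0$. Leading terms multiply, so $\CO$ is a subring invariant under conjugation, and it contains $x$ or $x^{-1}$ for each $x\ne0$. It is local, with maximal ideal $\fm$ say. The central subfield $\C$ maps isomorphically onto $\CO/\fm$.

\subsection{Construction of the volume cocycle}

Let $E$ be a two-dimensional space over $\CD$. A \emph{lattice} in $E$ is the $\CO$-span $\Xi$ of a basis. A line $\ell\subset E$ reduces to a line in $\Xi/\Xi\fm\cong\C^2$. Let $\vol_\Xi(\ell_0,\dots,\ell_3)$ be the signed volume of the ideal hyperbolic tetrahedron spanned by the four reductions in $\PP^1(\C)$. It is an alternating cocycle, and it vanishes unless the reductions are distinct. Since $\CO$ is invariant and $\C$ is central, it depends only on the class of $\Xi$ under $\Xi\sim\Xi a$, $a\in\CD^\times$.

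Three distinct lines are spanned by $e_1,e_2,e_1+e_2$ for a basis that is unique up to a common scalar. By Nakayama's lemma, their reductions are distinct exactly for the class of $e_1\CO+e_2\CO$. Hence the sum over all classes
\[
\vol=\sum_{[\Xi]}\vol_\Xi
\]
has at most one nonzero term. It is a $GL(E)$-invariant alternating cocycle bounded by $v_3$. On the lines spanned by $e_1,e_2,e_1+e_2,e_1z+e_2$ its value is the Bloch--Wigner dilogarithm of the residue of $z$ if $z\in\CO^\times$, and is zero otherwise. The same construction applies to left vector spaces.

A \emph{configuration} $c=(E;v_0,\dots,v_k)$ is a space with a spanning tuple of vectors. Let $d_ic$ be the configuration obtained by omitting $v_i$ and passing to the span of the others. Let $r_ic$ be obtained by dividing by $v_i$ and then omitting it. For $k=3$, let $\vol(c)$ be the volume of the four lines if $\dim E=2$ and all $v_i\neq0$, and let it be zero otherwise.

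\begin{lem}\label{lem:five}
For every configuration $c$ of five vectors,
\[
\sum_i(-1)^i\vol(d_ic)=\sum_i(-1)^i\vol(r_ic).
\]
\end{lem}

\begin{proof}
Suppose some $v_j$ is zero or lies outside the span of the others. Then $d_jc\cong r_jc$. All the other terms vanish, because $v_j$ keeps its property in them.

Otherwise $d_ic$ has dimension $\dim E$ and $r_ic$ has dimension $\dim E-1$. If $\dim E=2$, the identity is the cocycle relation. The only other case with nonzero terms is $\dim E=3$, where we must show that the right side vanishes.

Let $c^\sharp$ be the Gale dual of $c$. This is the dual of the space of relations among the $v_i$, with the coordinate functionals as vectors. It is a two-dimensional left space with five nonzero vectors, and $(r_ic)^\sharp=d_i(c^\sharp)$. So it suffices to show that four vectors in dimension two have the same volume as their dual.

The vectors are pairwise independent if and only if their duals are. In that case normalize them to $e_1,e_2,e_1+e_2,e_1z+e_2$. The relations $(a_0,\dots,a_3)$ satisfy
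\[
-a_0=za_3+a_2,\qquad -a_1=a_3+a_2 .
\]
Thus the functionals $a_3,a_2,a_1,a_0$ are in normal form with the same parameter $z$. The reversal of four objects is an even permutation, so the volumes agree.
\end{proof}

\begin{prop}\label{prop:cocycle}
There are bounded classes $\beta_N\in H^3_b(GL_N(\CD);\R)$ of norm at most $v_3N^3$ with the following properties.
\begin{enumerate}
\item $\beta_1=0$, and $\beta_{N+N'}$ restricts to $\beta_N+\beta_{N'}$ on $GL_N\times GL_{N'}$.
\item Let $\Gamma$ be countable, and let $\Gamma\to GL_2(\CO)$ have injective reduction $\Gamma\to PGL_2(\C)$. Then $\beta_2$ and the bounded volume class of $PGL_2(\C)$ have the same pullback to $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
We follow \cite{BBI}. Consider complete flags $F_i^\bullet$ in $\CD^N$, and choose vectors $v_i^j\in F_i^j\setminus F_i^{j-1}$. For $J=(j_0,\dots,j_k)$ with $0\le j_i<N$ put
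\[
c_J=\Big(\sum_iF_i^{j_i+1}\Big/\sum_iF_i^{j_i};\ v_0^{j_0+1},\dots,v_k^{j_k+1}\Big).
\]
Define $B(F_0,\dots,F_3)=\sum_J\vol(c_J)$. This does not depend on the vectors chosen.

For five flags, sum Lemma \ref{lem:five} over all $J$. Raising $j_i$ by one turns $d_ic_J$ into $r_ic_J$, and $r_ic_J$ is the zero space when $j_i=N-1$. So the sum of $\vol(d_ic_J)-\vol(r_ic_J)$ over $j_i$ telescopes to the term $d_ic_J$ with $j_i=0$. This is the configuration of the other four flags. Hence $B$ is a cocycle.

Fix $j_0,j_1,j_2$. The dimension of the span of the first two vectors of $c_J$ does not increase with $j_3$. If $\vol(c_J)\ne0$, it drops from two to one at the next step. So at most one $j_3$ contributes, and $|B|\le v_3N^3$. Let $\beta_N$ be the class of $B(g_0F,\dots,g_3F)$. It does not depend on the flag $F$.

Suppose all four flags contain the same subspace $E$ as their $N$-th step. If some $j_i\ge N$ and another $j_{i'}<N$, then $c_J$ contains a zero vector. Hence $B$ is the sum of its values on $E$ and on the quotient, which gives (1).

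For (2), note that $B=\vol$ in rank two. Choose a line whose reduction has a free $\Gamma$-orbit. Distinct points of its orbit have distinct reductions, so $\vol=\vol_{\CO^2}$ on the orbit.
\end{proof}

By (1), the $\beta_N$ define a primitive class $\beta\in H^3(BGL(\CD)^+;\R)$. Composing it with the Hurewicz map gives a homomorphism
\[
b:K_3(\CD)_\Q\to\R .
\]
A local system $V$ on a closed oriented 3-manifold $W$ gives a map from $W$ to the $K$-theory space. Rationally this map has components $\kappa_i(V)\in H^i(W;K_i(\CD)_\Q)$. We put
\[
[W,V]=\langle\kappa_3(V),[W]\rangle\in K_3(\CD)_\Q,\qquad \Vol(W,V)=\langle\beta,V_*[W]\rangle .
\]
The element $[W,V]$ is the image of $V_*[W]$ in the indecomposables of $H_3(BGL(\CD)^+;\Q)$, and a primitive class vanishes on decomposables. Therefore
\begin{equation}\label{eq:bvol}
b([W,V])=\Vol(W,V).
\end{equation}

\part{Construction of the volume classes}

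We first construct the local system of Theorem \ref{thm:realize}. We then express its class in $K_3$ through a sheaf on a grid and deduce the main theorems.

\section{Construction of the local system}\label{sec:realize}

\subsection{The pieces and their deformations}

Both sides of Theorem \ref{thm:realize} are additive under connected sum, when we use the free product of representations. So we assume that $W$ is prime. If $W$ has no hyperbolic piece, we take $V$ trivial.

Otherwise consider its torus decomposition. We fiber each twisted $I$-bundle over the Klein bottle over the M\"obius band. The orientation characters of the bases of the Seifert pieces are trivial on the boundary tori. They therefore extend, trivially on the hyperbolic pieces, to a character of $\pi_1W$. Let $\widetilde W\to W$ be the corresponding double cover, which may be disconnected. After absorbing the pieces $T^2\times I$, the manifold $\widetilde W$ is cut by incompressible tori into pieces $X_\alpha$ of two kinds:
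\begin{itemize}
\item hyperbolic manifolds of finite volume;
\item Seifert manifolds with nonempty boundary over orientable hyperbolic orbifolds.
\end{itemize}
We shall construct a local system $\widetilde V$ of rank two on $\widetilde W$ with
\begin{equation}\label{eq:ranktwo}
\Vol(\widetilde W,\widetilde V)=v_3\|\widetilde W\| .
\end{equation}
This suffices. The direct image $V$ of $\widetilde V$ pulls back to the sum of $\widetilde V$ and its translate by the deck transformation. So $\Vol(W,V)=\Vol(\widetilde W,\widetilde V)=2v_3\|W\|$.

Define $\bar\rho_\alpha:\pi_1X_\alpha\to PSL_2(\C)$ as the holonomy of the complete hyperbolic structure, compatible with the orientation, or as the holonomy of a complete finite-area structure on the base. A boundary torus $T$ then acts by translations, up to conjugacy. They are given by a nonzero class $\theta\in H^1(T;\C)$. For a hyperbolic piece, $\theta$ is not a multiple of a real class. For a Seifert piece, $\theta$ vanishes on the fiber.

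Choose $t_\alpha\in H^1(X_\alpha;\R)$ whose restriction to each boundary torus is linearly independent of the class $\theta$ of that torus. For a hyperbolic piece a generic class works, since each boundary torus has nonzero image in $H_1(X_\alpha;\Q)$. For a Seifert piece we take a class that is nonzero on the fiber.

A lift of $\bar\rho_\alpha$ to $SL_2(\C)$ restricts on each boundary torus to a sign character times a unipotent representation.

\begin{lem}\label{lem:spin}
The lifts $\rho_\alpha$ can be chosen so that the two sign characters on each torus agree.
\end{lem}

\begin{proof}
Let $E_\alpha$ be the flat $PSL_2(\C)$-bundle on $X_\alpha$. On the boundary it reduces to the contractible unipotent subgroup, so it has a preferred trivialization up to homotopy. These trivializations glue the $E_\alpha$ to a bundle $E$ on $\widetilde W$. A lift of $E$ to $SL_2(\C)$ gives lifts $\rho_\alpha$ as required.

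For a hyperbolic piece, the developing map reduces $E_\alpha$ to the oriented frame bundle of $X_\alpha$. For a Seifert piece it reduces $E_\alpha$ to the frame bundle of the normal planes to the fibers, and adding the fiber direction again gives the frame bundle of $X_\alpha$. In both cases the preferred trivialization is a translation-invariant oriented framing along the boundary tori. Any two such framings are homotopic. So $E$ is isomorphic to the extension of the frame bundle of $\widetilde W$, and $\widetilde W$ is spin.
\end{proof}

\begin{lem}\label{lem:deform}
Let $T_1,\dots,T_k$ be the boundary tori of $X_\alpha$, with sign characters $\mathrm{sg}_j$ and classes $\theta_j$. There is an analytic family $\rho_\alpha(z)$ of $SL_2(\C)$-representations, for $z$ near $0\in\C^k$, with $\rho_\alpha(0)=\rho_\alpha$. Its eigencharacters on $T_j$ are
\[
\mathrm{sg}_j\cdot\exp(\pm z_j\,\theta_j(z)),
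\]
where $\theta_j(z)\in H^1(T_j;\C)$ is analytic and $\theta_j(0)$ is a nonzero multiple of $\theta_j$.
\end{lem}

\begin{proof}
For a hyperbolic piece this is Thurston's deformation space \cite[\S5.8]{Th}, in the form of \cite[\S4]{NZ}.

For a Seifert piece, the group of the base orbifold $B$ is a free product of cyclic groups. So its representations in $PSL_2(\C)$ form a manifold. At $\bar\rho_\alpha$ we have $H^2(B,\del B;\mathfrak{sl}_2)\cong H_0(B;\mathfrak{sl}_2)=0$. Hence restriction of $H^1(B;\mathfrak{sl}_2)$ to the boundary circles is onto. The trace is a submersion at a parabolic element, so the tuple of boundary traces is a submersion. Use a local section to prescribe these traces to be $\pm2\cosh z_j$, and lift to $SL_2(\C)$ by continuity. The fiber acts by a constant sign, so $\theta_j(z)$ is constant.
\end{proof}

We rescale $\theta_j$ so that $\theta_j(0)=\theta_j$. If $z_1,\dots,z_k\in\F^\times$ have positive valuation, we can substitute them into the power series of Lemma \ref{lem:deform}. We obtain a representation over the valuation ring of $\F$,
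\begin{equation}\label{eq:sigma}
\varrho_\alpha=\rho_\alpha(z)\otimes\exp(\e\,t_\alpha),
\end{equation}
whose reduction is $\rho_\alpha$. On $T_j$ it has the two distinct eigencharacters
\begin{equation}\label{eq:chi}
\psi^\pm=\mathrm{sg}_j\cdot\exp\big(\e\,t_\alpha\pm z_j\theta_j(z)\big).
\end{equation}
So it is isomorphic to $\psi^+\oplus\psi^-$ over $\F$.

\subsection{Gluing along the tori}

Fix a basis $\gamma_1,\gamma_2$ of $\pi_1T$. Let $\psi:\pi_1T\to\F^\times$ be a character that reduces to a sign character $\mathrm{sg}$. Let $w(\psi)\in H^1(T;\C)\otimes\F$ be the vector with coordinates $\mathrm{sg}(\gamma_i)\psi(\gamma_i)-1$.

\begin{defn}
The character $\psi$ has \emph{direction} $[a]\in\PP(H^1(T;\C))$ if
\[
w(\psi)=xa+ya',\qquad x,y\in\F^\times,\quad v(y)=\sqrt2\,v(x)>0,
\]
for a basis $a,a'$ of $H^1(T;\C)$.
\end{defn}

This condition does not depend on $a'$ or on the scale of $a$. So Lemma \ref{lem:aut} has the following consequence: \emph{two characters with the same reduction and the same direction differ by an automorphism of $\F$, and hence are conjugate in $\CD$.}

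\begin{lem}\label{lem:direction}
Let $t$ be the restriction of $t_\alpha$ to $T_j$, and let $I$ be the involution of $\PP(H^1(T_j;\C))$ that fixes $[t]$ and $[\theta_j]$. For each point $P$ there is $z_j\in\F^\times$ with $v(z_j)\ge1/\sqrt2$ such that $\psi^+$ has direction $P$ and $\psi^-$ has direction $I(P)$. This holds for all values of the other $z_i$ with $v(z_i)\ge1/\sqrt2$.
\end{lem}

\begin{proof}
If $P=[t+c\theta_j]$ with $c\in\C$, put $z_j=c\e+\e^{\sqrt2}$. Then \eqref{eq:chi} gives
\[
w(\psi^\pm)=\e\,(t\pm c\theta_j)\pm\e^{\sqrt2}\theta_j+(\text{terms of valuation}\ge1+1/\sqrt2),
\]
and $1+1/\sqrt2>\sqrt2$. If $P=[\theta_j]$, put $z_j=\e^{1/\sqrt2}$. Then
\[
w(\psi^\pm)=\pm\e^{1/\sqrt2}\theta_j+\e\,t+(\text{terms of valuation}\ge\sqrt2).
\]
In both cases the directions are as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Let $T$ be one of the cutting tori. Its two sides give two involutions $I,I'$ of $\PP(H^1(T;\C))$. The M\"obius transformation $I'I$ has a fixed point $P$, and then $I(P)=I'(P)$. Apply Lemma \ref{lem:direction} with this $P$ on both sides. We can do so for all tori at once, since each side of each torus has its own parameter.

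By Lemma \ref{lem:spin}, the characters $\psi^+$ on the two sides of $T$ have the same reduction, and they now have the same direction. The same is true of $\psi^-$. So the two restrictions to $T$ of the representations \eqref{eq:sigma} are isomorphic over $\CD$, by a matrix that is diagonal in eigenbases. These isomorphisms glue the $\varrho_\alpha$ to a local system $\widetilde V$.

It remains to prove \eqref{eq:ranktwo}. Let $\eta\in H^3_b(\widetilde W;\R)$ be the pullback of $\beta_2$. The bounded cohomology of a torus vanishes in positive degrees. So $\eta$ lifts uniquely to a bounded class relative to the cutting tori, and
\[
\langle\eta,[\widetilde W]\rangle=\sum_\alpha\langle\eta_\alpha,[X_\alpha,\del X_\alpha]\rangle .
\]
Here $\eta_\alpha$ is the unique relative bounded lift of $\eta|_{X_\alpha}$.

A Seifert piece has zero relative simplicial volume, so its term vanishes. On a hyperbolic piece, Proposition \ref{prop:cocycle}(2) shows that $\eta|_{X_\alpha}$ is the bounded volume class of the complete structure. So its term is $\vol(X_\alpha)$ \cite{BBI2}. The sum of these volumes is $v_3\|\widetilde W\|$.
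\end{proof}

\section{Construction of the $K_3$-class}\label{sec:K3}

In this section we fix $\Omega$ and $\delta$ as in Definition \ref{def:adm}. For $Q\subset\R^3$ finite, let $N_Q(\bL)$ be the number of points of $\bL$ lying over $Q$ under the projection $q$. We shall prove the following estimate.

\begin{thm}\label{thm:legendrian}
Let $\CG\subset\R^3$ have full measure. There are a finite set $Q\subset\CG$ and a constant $C$ such that
\[
\|\bL\|\le C\,(1+N_Q(\bL))^3
\]
for every admissible $\bL$ for which $Q$ consists of regular values of $q|_{\bL}$.
\end{thm}

\subsection{The grid and the connecting homomorphism}

Let $w_1,\dots,w_4\in\R^3$ be the vertices of a simplex centered at $0$. Take them so small that every covector in $\Omega\cup T_\delta\Omega$ is positive on each $\del_t+w_i$. We use these four vectors as a basis of $\R^4$. The vector $\del_t$ lies in the interior of the positive orthant. A \emph{box} is a product of open intervals of length at most $2$ in these coordinates. Its \emph{top corner} is the tuple of upper endpoints.

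Choose $y_0\in\R^4$ so that $q(y)\in\CG$ for all $y\in y_0+\Z[\tfrac12]^4$. Almost every $y_0$ has this property. Fix a ball containing the fronts of $\Omega$ and $T_\delta\Omega$. The sheaves of Proposition \ref{prop:double} are locally constant outside this ball, so they vanish there. We regard them as sheaves on the torus $Y=\R^4/l\Z^4$, for an integer $l$ much larger than the ball.

Let $\CP_k$ be the face poset of the cubical grid on $Y$ with vertices $y_0+2^{-k}\Z^4$. The open star $U_\sigma$ of a cell is a box, and $U_\tau\subset U_\sigma$ when $\tau\ge\sigma$.

Let $A$ be a $\kk$-algebra. Suppose that $\sigma\mapsto\CC_\sigma$ is a diagram of small stable categories on $\CP_k$. Suppose it contains the constant diagram $\Perf(A)$ as full subcategories, and that each inclusion has a right adjoint. Let $\CQ_\sigma=\CC_\sigma/\Perf(A)$, which we identify with the kernel of that adjoint. By additivity \cite{Wa} we have natural cofiber sequences
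\[
K(A)\to K(\CC_\sigma)\to K(\CQ_\sigma).
\]
The nerve of $\CP_k$ is $Y$. So the connecting maps, followed by evaluation on $[Y]$, give
\begin{equation}\label{eq:del}
\del:K_0\big(\lim_\sigma\CQ_\sigma\big)\to\pi_0\Map(Y,\Sigma K(A))\to H^4(Y;K_3(A)_\Q)=K_3(A)_\Q .
\end{equation}
This homomorphism is natural in $A$ and in the diagram. We apply it to two diagrams.

\begin{defn}
\begin{enumerate}
\item For an admissible $\bL$ and a box $U$, let $\CC_A(U)$ be the category of sheaves of $A$-modules on $U$ with microsupport in $\bL^{(2)}$ and with perfect sections over every box in $U$. The constant sheaves form a copy of $\Perf(A)$, with right adjoint $\Gamma(U;-)$. Let $\CQ_A(U)$ be the quotient. The \emph{fine diagram} is $\sigma\mapsto\CC_A(U_\sigma)$.
\item The \emph{coarse diagram} is $\sigma\mapsto\Fun(\CP_{k,\ge\sigma},\Perf A)$. The constant functors form a copy of $\Perf(A)$, with right adjoint given by evaluation at $\sigma$.
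\end{enumerate}
\end{defn}

All these categories and their quotients are idempotent complete. The coarse diagram does not depend on $\bL$. The functors
\begin{equation}\label{eq:coarse}
F\mapsto\big(\Gamma(U_\tau;F)\big)_{\tau\ge\sigma}
\end{equation}
map the fine diagram to the coarse one and are the identity on constants. So they preserve $\del$.

\subsection{Statement of the estimates}

For each admissible $\bL$, let $V_\bL$ be the local system of Theorem \ref{thm:realize}. Let $F_\bL$ be the sheaf of $\CD[u^{\pm1}]$-modules obtained from it by Proposition \ref{prop:double}. The next two propositions are proved in Part 2.

\begin{prop}[Dimension estimate]\label{prop:dim}
The sheaves of Proposition \ref{prop:double} have perfect sections over every box. If $B$ is a box with top corner $y$, and $q(y)$ is a regular value of $q|_\bL$, then
\[
\dim\Gamma(B;F_\bL)\le8\,N_{\{q(y)\}}(\bL).
\]
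\end{prop}

The two halves $\bL$ and $T_\delta\bL$ of the microsupport contribute opposite volumes, so we have to discard one of them. This can be done at a scale that does not depend on $\bL$.

\begin{prop}[Uniform splitting]\label{prop:split}
There is an integer $k$ with the following property. For every admissible $\bL$, the image of $F_\bL$ in $\lim_{\sigma\in\CP_k}\CQ_{\CD[u^{\pm1}]}(U_\sigma)$ has a direct summand $G_\bL$ whose microlocalization is $V_\bL\otimes\kk$ on $\bL$ and zero on $T_\delta\bL$.
\end{prop}

We fix this $k$ from now on.

\subsection{Computation of the class}

In Appendix \ref{app:K} we construct an Euler characteristic $\chi:K(R[u^{\pm1}])\to K(R)$, for $R=\Z$ and for von Neumann regular rings $R$.

\begin{prop}\label{prop:gysin}
We have $\chi(\del G_\bL)=\pm[\bL,V_\bL]$ in $K_3(\CD)_\Q$.
\end{prop}

\begin{proof}
Write $\Lambda=\bL^{(2)}$, and let $A$ be $\kk$ or $\CD[u^{\pm1}]$. For $y\in Y$, microlocalization gives a functor
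\[
\colim_{U\ni y}\CQ_A(U)\longrightarrow\prod_{\xi\in\Lambda,\ \pi(\xi)=y}\Perf(A).
\]
It is fully faithful by Lemma \ref{lem:sato} below, and its source is idempotent complete. Apply Proposition \ref{prop:double} to the trivial local system of rank one. The resulting sheaf has a generator as its microstalk in every factor. So the functor is an equivalence.

Since $K$-theory commutes with filtered colimits, sheafification gives a cofiber sequence of sheaves of spectra on $Y$,
\[
K(A)_Y\to\CK_A\to\pi_*K(A)_\Lambda\xrightarrow{\ d_A\ }\Sigma K(A)_Y .
\]
The class $\del G_\bL$ is obtained by applying $d_A$ to the section that classifies $m(G_\bL)$ and evaluating on $[Y]$.

First take $A=\kk$. Rationalize, and compose $d_\kk$ with the unit map. We get a morphism $\pi_*\Q_\Lambda\to\bigoplus_{i\ge0}K_i(\kk)_\Q[i+1]$. The map $\pi|_\Lambda$ is proper with finite fibers, and $\dim\Lambda=\dim Y-1$. By Verdier duality, the components of this morphism are classes
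\[
c_i\in H^i(\Lambda;\mathrm{or}_\Lambda)\otimes K_i(\kk)_\Q .
\]
On cohomology the $i$-th component acts as cup product with $c_i$ followed by the Gysin map.

The class $c_0$ is the class of the extension $\pi_0\CK_\kk$. We compute it at a regular point of the front. There the front is a hypersurface $H$ bounding two closed sides $Y_+$ and $Y_-$. A germ of $\CC_\kk$ is a morphism between its stalks on the two sides. So the extension is the Mayer--Vietoris sequence
\[
0\to\Z_Y\to\Z_{Y_+}\oplus\Z_{Y_-}\to\Z_H\to0,
\]
whose class is a generator. As $\bL$ is connected, $c_0|_\bL$ is plus or minus the orientation of $\bL$.

Tensor product with perfect $\CD$-modules maps the sequence for $\kk$ to the sequence for $\CD[u^{\pm1}]$. The local system $V_\bL\otimes\kk$ is the product of the unit with $V_\bL$. Therefore
\[
\del G_\bL=\sum_{i=0}^3\big\langle c_i\cup\kappa_{3-i}(V_\bL),[\bL]\big\rangle ,
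\]
where the coefficients are multiplied by the pairing $K_i(\kk)\otimes K_{3-i}(\CD)\to K_3(\CD[u^{\pm1}])$. By Lemma \ref{lem:euler}, $\chi$ annihilates the terms with $i>0$. It sends the remaining term to $\pm[\bL,V_\bL]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:legendrian}]
Let $Q\subset\CG$ be the projection of the set of vertices of $\CP_k$ in a fundamental cube centered near our ball. Let $S$ be the set of admissible $\bL$ for which $Q$ consists of regular values. Put $n_\bL=1+N_Q(\bL)$ and
\[
R=\prod_{\bL\in S}M_{n_\bL}(\CD).
\]
This ring is von Neumann regular. The projections and Morita equivalence give a functor
\[
\Perf(R[u^{\pm1}])\longrightarrow\prod_{\bL\in S}\Perf(\CD[u^{\pm1}]).
\]
It is fully faithful, as one checks on the free module. Its essential image consists of the families of dimension $O(n_\bL)$. Indeed, these are the summands of the images of finite sums of $R[u^{\pm1}]$ and its shift. The same description therefore holds for the categories of the coarse diagram, for their quotients, and for the limit of these quotients over $\CP_k$.

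By Proposition \ref{prop:dim} we have $\dim\Gamma(U_\tau;F_\bL)\le8n_\bL$ for all $\tau$. In the $\sigma$-th coarse quotient, the image of $F_\bL$ takes the values
\[
\Cone\big(\Gamma(U_\sigma;F_\bL)\to\Gamma(U_\tau;F_\bL)\big).
\]
These have dimension at most $16n_\bL$. The same bound holds for the image of its summand $G_\bL$. So the images of all the $G_\bL$ under \eqref{eq:coarse} are the components of a single object $G$ over $R[u^{\pm1}]$.

Put $\xi=\chi(\del G)\in K_3(R)_\Q$. By naturality and Proposition \ref{prop:gysin}, its $\bL$-th projection to $K_3(\CD)_\Q$ is $\pm[\bL,V_\bL]$. The Hurewicz image of $\xi$ is represented by a rational 3-cycle $c$ in the bar complex of $GL_N(R)$, for some $N$. The $\bL$-th projection of $c$ is a cycle in
\[
GL_N(M_{n_\bL}(\CD))=GL_{Nn_\bL}(\CD)
\]
with $\ell^1$-norm at most $\|c\|_1$. Theorem \ref{thm:realize}, equation \eqref{eq:bvol} and Proposition \ref{prop:cocycle} now give
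\[
2v_3\|\bL\|=\big|b([\bL,V_\bL])\big|\le v_3\,(Nn_\bL)^3\,\|c\|_1 .
\]
Neither $N$ nor $c$ depends on $\bL$.
\end{proof}

\section{Wrap-up of the proofs of the main theorems}

Take $X_0,\delta,\iota,j$ from Lemma \ref{lem:embed}, and put $\Omega=j(X_0\times[-\delta/3,\delta/3])$. Then $\Omega\cap T_\delta\Omega=\emptyset$. Let $\CG\subset\R^3$ be the set of points that are regular values of $q\circ\iota$ on each 3-cell of $\fc$ and lie outside the images of the other cells. By Sard's theorem it has full measure. The last estimate that we need is also proved in Part 2.

\begin{prop}[Intersection estimate]\label{prop:int}
For each $x\in\CG$ there is an integer $m_x$ with the following property. Let $L\subset\widehat X$ be a closed 3-manifold transverse to the cocores. Then, for all large $s$, the point $x$ is a regular value of $q\circ\iota$ on $\varphi^{-s}(L)$, with at most $m_x\,n(L)$ preimages.
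\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Q$ be given by Theorem \ref{thm:legendrian}. For large $s$, the Lagrangian $\varphi^{-s}(L)$ lies in the interior of $X_0$. The form $\lambda$ has a primitive $f$ on it with $|f|<\delta/3$, since the flow scales primitives by $e^{-s}$.

The image under $j$ of the graph of $f$ is a Legendrian $\bL$ in the interior of $\Omega$, diffeomorphic to $L$. Since $L$ is embedded and $j$ is injective on $X_0\times[-2\delta,2\delta]$, it satisfies Definition \ref{def:adm}(1). For large $s$, Proposition \ref{prop:int} shows that $Q$ consists of regular values and that
\[
N_Q(\bL)\le n(L)\sum_{x\in Q}m_x .
\]
A small perturbation makes $\bL$ admissible and preserves these properties. Now apply Theorem \ref{thm:legendrian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
We use a Crofton argument, as in \cite{CGG}. Choose compactly supported Hamiltonians $H_1,\dots,H_k$ whose vector fields span $T\widehat X$ along $X$. Let $\psi_a$ be the time-one map of $\sum a_iH_i$, for $a$ in a small closed ball $B\subset\R^k$. Let $D$ be a compact part of the union of the cocores that contains all their points in $\bigcup_a\psi_a(X)$ in its interior.

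The map $\Psi:B\times D\to\widehat X$, $(a,x)\mapsto\psi_a^{-1}(x)$, is a submersion over $X$. By the coarea formula, the $k$-dimensional measure of $\Psi^{-1}(L)$ is at most $C'\Area(L)$, with $C'$ independent of $L$. Projecting to $B$ gives
\[
\int_B\#(\psi_a(L)\cap D)\,da\le C'\Area(L).
\]
For almost all $a$ the intersection is transverse. So some $\psi_a(L)$ is transverse to the cocores and has $n(\psi_a(L))\le C''\Area(L)$. Apply Theorem \ref{thm:main} to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
After applying the Liouville flow, which preserves $n(L)$, we may assume that $L$ is conical near $\del X$ and outside $X$.

Let $X'$ be obtained from two copies of $X$ by attaching $T^*(\Lambda\times[0,1])$ along the two copies of $\Lambda$. A Morse function on $\Lambda$ decomposes this attachment into Weinstein handles whose cores make up $\Lambda\times[0,1]$. They are attached away from the old cocores. So $X'$ is a Weinstein domain, and its cocores are two copies of each $D_j$ together with finitely many cotangent fibers of $\Lambda\times[0,1]$. The bundle $TX'$ is the pullback of $TX$ under the folding map $X'\to X$, which is defined up to homotopy. Hence $c_1(X')=0$.

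The two copies of $L\cap X$ and $\Lambda\times[0,1]$ form a closed Lagrangian diffeomorphic to $DL$. It is exact, because a primitive on $L$ is locally constant on $\Lambda$ and we can use the same primitive on both copies. It meets the cocores of $X'$ in $2n(L)+n_0$ points, where $n_0$ depends only on the Morse function. Apply Theorem \ref{thm:main} to $X'$. For the last assertion, note that the ball has no cocores.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knot}]
We have $c_1(T^*M)=0$, since $M$ is oriented. Choose a Morse function on $M$ with a single local maximum, located on $K$. The associated compactly supported exact deformation of the canonical Liouville form is Weinstein. Its only cocore is the cotangent fiber over the maximum, and $L$ misses this fiber. So $n(L)=0$ in Theorem \ref{thm:filling}.
\end{proof}

\part{Uniform estimates}

It remains to prove Propositions \ref{prop:dim}, \ref{prop:split} and \ref{prop:int}, and the lemma used in Proposition \ref{prop:gysin}.

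\section{Uniform splitting of the doubled sheaves}

In this section $A$ is any $\kk$-algebra, and sheaves need not be constructible. For a box $U$, let $\widehat\CQ(U)$ be the quotient of the category of all sheaves of $A$-modules on $U$ by the constant sheaves. The quotient functor can be written as
\[
G\mapsto G^U=\Cone\big(\Gamma(U;G)_U\to G\big).
\]
Since $\Gamma(U;G^U)=0$, morphisms from $F$ to $G$ in $\widehat\CQ(U)$ are given by $\Hom_U(F,G^U)$. In particular, $\CQ_A(U)$ is a full subcategory of $\widehat\CQ(U)$. Constant sheaves have no microsupport at infinity, so microlocalization factors through $\widehat\CQ(U)$.

\begin{lem}\label{lem:sato}
For all sheaves $F,G$ defined near $y$, microlocalization induces an isomorphism
\[
\colim_{U\ni y}\Hom_{\widehat\CQ(U)}(F,G)\longrightarrow\big(\pi_*\mhom(F,G)\big)_y .
\]
\end{lem}

\begin{proof}
Let $\Delta$ be the diagonal, and put $\CH(F,G)=\mathcal Hom(\mathrm{pr}_2^*F,\mathrm{pr}_1^!G)$. Sato's triangle \cite[Theorem 4.3.2]{KS} is
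\[
\Delta^*\CH(F,G)[-4]\to\mathcal Hom(F,G)\to\pi_*\mhom(F,G).
\]
Apply it to $G^U$, which has the same microlocalization as $G$. The fiber of the map in the lemma is then a shift of $\colim_U\Gamma(U;\Delta^*\CH(F,G^U))$.

By \cite[Proposition 3.1.15]{KS}, the sections of $\CH(F,G^U)$ over $U'\times U'$ are
\[
\Hom\big(\Gamma_c(U';F),\Gamma(U';G^U)\big).
\]
So the fiber is a shift of the colimit of these complexes over all pairs of boxes $y\in U'\subset U$. The pairs with $U'=U$ are cofinal, and for them $\Gamma(U;G^U)=0$.
\end{proof}

\begin{lem}\label{lem:cech}
Let $\mathcal E$ be a presheaf of complexes on the boxes of $Y$, with sheafification $\mathcal E^+$. Then
\[
\colim_k\ \lim_{\sigma\in\CP_k}\mathcal E(U_\sigma)\simeq\Gamma(Y;\mathcal E^+).
\]
\end{lem}

\begin{proof}
Let $\mathcal E_k$ be the sheaf that is constructible for the $k$-th grid and has stalk $\mathcal E(U_\sigma)$ on the cell $\sigma$. Its global sections are $\lim_\sigma\mathcal E(U_\sigma)$. The stars of the cells containing a given point form a neighborhood basis of that point. So $\colim_k\mathcal E_k\to\mathcal E^+$ is an isomorphism on stalks. On the compact manifold $Y$, global sections commute with filtered colimits.
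\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
We treat all admissible Legendrians at once. Put
\[
\bF=\bigoplus_\bL F_\bL ,
\]
regarded as a sheaf of modules over $A=\big(\prod_\bL\CD\big)[u^{\pm1}]$. The microsupport of a direct sum lies in the closure of the union of the microsupports. So $\sing(\bF)$ lies in the disjoint union of the compact sets $\Omega$ and $T_\delta\Omega$. Hence the ring $H^0(S^*Y;\mhom(\bF,\bF))$ contains an idempotent $e$ that is the identity along $\Omega$ and zero along $T_\delta\Omega$.

Apply Lemma \ref{lem:cech} to the presheaf $U\mapsto\End_{\widehat\CQ(U)}(\bF)$. By Lemma \ref{lem:sato} we obtain a ring isomorphism
\[
\colim_k\ H^0\End_{\lim_{\CP_k}\widehat\CQ(U_\sigma)}(\bF)\ \cong\ H^0\big(S^*Y;\mhom(\bF,\bF)\big).
\]
Thus $e$ comes from some finite level $k$. After increasing $k$, it is idempotent at that level.

Now apply the $\bL$-th central idempotent of $A$. This gives an idempotent endomorphism of $F_\bL$ in $\lim_\sigma\widehat\CQ(U_\sigma)$, with coefficients in $\CD[u^{\pm1}]$. It is microlocally the identity on $\bL$ and zero on $T_\delta\bL$. By Proposition \ref{prop:dim}, $F_\bL$ lies in the full subcategory $\lim_\sigma\CQ_{\CD[u^{\pm1}]}(U_\sigma)$. That category is stable and idempotent complete, so the idempotent splits in it. Let $G_\bL$ be its image.
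\end{proof}

\section{Dimension and intersection estimates}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
Let $F$ be a sheaf as in Proposition \ref{prop:double}, with microstalks of rank $r$. We work on $\R^4$. Let $\gamma$ be the open negative orthant. All covectors in $\sing(F)$ are positive on the coordinate axes. By \cite[Propositions 3.5.3 and 5.2.3]{KS}, a box $B$ with top corner $y$ therefore satisfies
\[
\Gamma(B;F)\simeq\Gamma(y+\gamma;F).
\]
In particular, if $y$ is not on the front, we may shrink $B$ towards $y$ and find $\Gamma(B;F)\simeq F_y$.

In general, the vertical line through $y$ meets the front in a finite set. Indeed, $t$ is locally constant on the compact analytic set $\bL\cap q^{-1}(q(y))$, since $dt=p\,dq$. The set $y+\gamma$ is the increasing union of the sets $y-s\del_t+\gamma$ as $s\downarrow0$. For small $s>0$ their top corners lie on a segment that misses the front, so the restriction maps between their sections are isomorphisms. Hence $\Gamma(B;F)\simeq F_{y'}$ for a point $y'$ off the front with $q(y')=q(y)$.

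We can move $y'$ slightly without changing the stalk. We do this so that $q(y')$ is a regular value of $q|_\bL$ and the vertical line through $y'$ meets the front only at regular points. If $q(y)$ was a regular value, the number of points of $\bL$ over it is unchanged. Along this line the stalk of $F$ is zero far away, and at each crossing it changes by a microstalk. There are two crossings for each point of $\bL$ over $q(y')$. So $F_{y'}$ is perfect, and over $\CD$ its dimension is at most $2r\,N_{\{q(y')\}}(\bL)$. For $F_\bL$ we have $r=4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:int}]
The set $\Sigma=(q\circ\iota)^{-1}(x)$ is a 3-dimensional submanifold of $X_0$. By the choice of $\CG$, it meets $\fc$ only in 3-cells, and transversally. These cells are open in the compact set $\fc$. So $\Sigma\cap\fc$ consists of finitely many points, and we let $m_x$ be their number. Choose small disjoint discs $\Sigma_a\subset\Sigma$ around them.

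Let $X_1\subset\widehat X$ be a compact Liouville domain containing $L$ in its interior. The sets $\varphi^{-s}(X_1)$ shrink to $\fc$. So for large $s$, the intersection of $\varphi^{-s}(L)$ with $\Sigma$ lies in the discs $\Sigma_a$. It corresponds under $\varphi^s$ to the intersection of $L$ with the discs $\varphi^s(\Sigma_a)$.

Each $\Sigma_a$ is transverse to the stable manifold of a zero of index three, and no flow line leads from this zero to another one. By the inclination lemma, $\varphi^s(\Sigma_a)\cap X_1$ converges in $C^1$ to $D_j\cap X_1$, where $D_j$ is the cocore of this zero. For large $s$ it therefore meets $L$ transversally in $\#(L\cap D_j)\le n(L)$ points. Summing over $a$ proves the proposition.
\end{proof}

\appendix

\section{Euler characteristic of periodic complexes}\label{app:K}

\begin{lem}\label{lem:euler}
Let $R$ be $\Z$ or a von Neumann regular ring. There is a map $\chi:K(R[u^{\pm1}])\to K(R)$ that is natural in $R$, compatible with Morita equivalence, and left inverse to extension of scalars. We have $K_0(\kk)=\Z$. For $1\le i\le3$, the map $\chi$ rationally annihilates the image of
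\[
K_i(\kk)\otimes K_{3-i}(\CD)\to K_3(\CD[u^{\pm1}]).
\]
\end{lem}

\begin{proof}
Let $\mathrm{Per}(R)$ be the exact category of 2-periodic complexes $P$ of finitely generated projective $R$-modules. For our rings, the cycles $Z^0,Z^1$ of such a complex are finitely generated projective, and acyclic complexes are contractible. The localization of $\mathrm{Per}(R)$ at quasi-isomorphisms is $\Perf(R[u^{\pm1}])$. Waldhausen's fibration theorem \cite{Wa} gives a cofiber sequence
\[
K(\mathrm{Per}^{\mathrm{ac}}(R))\to K(\mathrm{Per}(R))\to K(R[u^{\pm1}]),
\]
whose first term is formed from the acyclic complexes.

Consider the map $[P^0]-[P^1]$ from the middle term to $K(R)$. On acyclic complexes there are natural exact sequences $0\to Z^i\to P^i\to Z^{i+1}\to0$ for $i\in\Z/2$. By additivity they give a nullhomotopy of this map on the first term. This defines $\chi$, and its first three properties are clear from the construction. Every perfect $\kk$-module is built from $\kk$ and its shift, so $\chi$ is an isomorphism $K_0(\kk)\to\Z$.

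Tensoring with finite-dimensional $\CD$-spaces is biexact and preserves the exact sequences just used. Therefore $\chi(a\cdot x)=\chi(a)\cdot x$ for $a\in K_i(\kk)$ and $x\in K_{3-i}(\CD)$. The groups $K_1(\Z)$, $K_2(\Z)$ and $K_3(\Z)$ are finite, which proves the last assertion.
\end{proof}

\section{Gradings and signs for the microlocal stack}

\begin{lem}\label{lem:trivial}
Let $\bL\subset J^1\R^3$ be a closed orientable Legendrian. Then $\msh_\bL$ is a constant sheaf of categories over $\kk$.
\end{lem}

\begin{proof}
The stack is classified by a map $\bL\to B\Pic(\kk)$. By Jin's theorem \cite[Theorem 1.1]{Jin}, this map is the composite of the stable Gauss map $\bL\to U/O$ and the delooped $J$-homomorphism.

Write $U/O\simeq S^1\times SU/SO$. The first component of the Gauss map is the Maslov class, which is even because $\bL$ is orientable. The space $SU/SO$ is simply connected, and its second homotopy group $\Z/2$ is detected by $w_2$ of the tautological bundle. This class pulls back to $w_2(\bL)$, which vanishes because orientable 3-manifolds are spin. So on the 2-skeleton of $\bL$, the Gauss map factors through the double cover of $S^1$.

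The generator of $\pi_1(U/O)$ acts by an odd shift, and even shifts of $\kk$ are isomorphic to $\kk$. Hence the classifying map is null on the 2-skeleton. The nullhomotopy extends over the 3-cells, since $\pi_3B\Pic(\kk)=\pi_1\kk=0$.
\end{proof}

\end{document}
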